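\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\Hc}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Mbar}{\overline M}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\lf}{\mathfrak l}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\uf}{\mathfrak u}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{{\textstyle\bigwedge}}
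\DeclareMathOperator{\taut}{taut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\im}{Im}

\title[Cycles of small dimension and Prym classes]{Cycles of small dimension on moduli of abelian varieties and the cohomology classes of Prym loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Hodge classes of small dimension on the moduli space of $g$-dimensional abelian varieties. For $g\geq12$ and every polarisation type, all Hodge classes of dimension at most $2g-4$ are tautological. For $g\geq18$ and principal polarisations, we prove the Hodge conjecture in dimensions up to $3g-10$, with a formula for each class in terms of lambda classes and Noether--Lefschetz cycles. It follows that for most covers of degree at least three, the cohomology class of the Prym locus equals its tautological projection. For the hyperelliptic locus we express the difference through critical $L$-values of cusp forms, and show that it is nonzero in large genus.
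\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Background}

\subsubsection{Tautological projection}
The moduli space $\A_{g,\delta}$ of abelian varieties with a polarisation of type $\delta$ has dimension $N_g=\binom{g+1}2$. Its tautological ring $R^\star(\A_g)$ is generated by the Chern classes $\lambda_i$ of the Hodge bundle, and the squarefree monomials in $\lambda_1,\ldots,\lambda_{g-1}$ form a basis \cite{vdG}. Because $\lambda_g$ vanishes on the boundary of a toroidal compactification, a cycle can be integrated against $\lambda_g$ times any tautological class. These integrals define its \textbf{tautological projection}, denoted $\taut$ \cite{CMOP,IL}. They depend only on the cohomology class of the cycle.

Faber's algorithm \cite{Fab} computes the projection of the Jacobian locus. Len, Molcho and Nabijou \cite{LMN} compute the projections of Prym loci of arbitrary degree and monodromy, including the hyperelliptic locus.

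\subsubsection{From the projection to the class}
What one would like to know is the class itself, and this can differ from its projection. For instance $[\A_1\times\A_{g-1}]$ is not tautological for $g=6$, $g=12$ and even $g\geq16$ \cite{COP,IL}.

The general results available for large $g$ concern small codimension. Ta\"ibi \cite[Theorem~33]{HT} shows that algebraic classes of codimension less than $g-1$ on $\A_g$ are tautological. See \cite{CPT} for further low-degree calculations and \cite{GGI,Yao} for codimension $g-1$. Loci coming from curves lie at the opposite end of the cohomology, since their dimension is at most linear in $g$. Hard Lefschetz carries Ta\"ibi's bound only to dimensions less than $g-1$, where the tautological ring is already zero.

\subsection{Cycles of small dimension}
A \textbf{Hodge class of dimension $k$} on a smooth variety of dimension $k+c$ is a rational class in $W_{2c}H^{2c}\cap F^c$. Classes of $k$-dimensional algebraic cycles are Hodge classes.

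\begin{mainthm}[Section~\ref{sec:A}]\label{A}
Let $g\geq12$, and let $X$ be the quotient of Siegel space by an arithmetic subgroup of $\Sp_{2g}(\Q)$. Every Hodge class of dimension at most $2g-4$ on $X$ is a polynomial in the lambda classes.

In particular, every cycle of dimension at most $2g-4$ on $\A_{g,\delta}$ is homologous to its tautological projection.
\end{mainthm}

For principal polarisations we also describe the non-tautological classes that come next. Let $f$ run over the normalised eigenforms in the space $S_{2g}$ of cusp forms of weight $2g$ for $\SL_2(\Z)$. We show that
\[
\Delta=[\A_1\times\A_{g-1}]-\taut[\A_1\times\A_{g-1}]
\]
splits into Hecke eigenclasses as $\Delta=\sum_f\Delta_f$. We also construct maps
\[
\partial_f\colon H^\star(\A_g)\to H^{\star-2g+2}(\A_{g-2}),
\]
computed on a cycle by intersecting its closure with the boundary of torus rank two (Proposition~\ref{boundary}). The number $\partial_f\Delta$ is never zero.

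\begin{mainthm}[Section~\ref{sec:B}]\label{B}
Let $g\geq18$ and let $\gamma$ be a Hodge class of dimension at most $3g-10$ on $\A_g$. Then each $\partial_f\gamma$ is tautological. Writing it in squarefree monomials in $\lambda_1,\ldots,\lambda_{g-3}$ and reading these on $\A_g$, we have
\[
\gamma=\taut(\gamma)+\sum_f\frac{\partial_f\gamma}{\partial_f\Delta}\,\Delta_f .
\]
Consequently, in dimensions at most $3g-10$:
\begin{enumerate}
\item The Hodge conjecture holds. The Hodge classes are generated, over the tautological ring, by $1$ and the loci of abelian varieties containing an elliptic curve.
\item The Hodge classes of codimension $c$ span a space isomorphic to
\[
R^c(\A_g)\oplus\big(S_{2g}^\vee\otimes R^{c-g+1}(\A_{g-2})\big).
\]
\item The least dimension of a cycle with non-tautological cohomology class is $2g-2$.
\end{enumerate}
\end{mainthm}

\subsection{Applications}

\subsubsection{Prym classes}
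Consider connected covers of degree $d$ of curves of genus $h$, with $b$ branch points and a ramification divisor of degree $r\geq b$. Their Prym varieties have dimension $\tilde g=(d-1)(h-1)+r/2$. Fix monodromy data for which the polarisation type $\delta$ is constant. The \textbf{Prym class} of \cite{LMN} is the pushforward of the fundamental class of the compactified space of covers. We restrict it to $\A_{\tilde g,\delta}$.

\begin{mainthm}[Section~\ref{sec:C}]\label{C}
If $\tilde g\geq12$ and $(2d-5)(h-1)+r-b\geq4$, then the Prym class equals its tautological projection in $H^\star(\A_{\tilde g,\delta})$. The second inequality holds, whatever the ramification, in each of the ranges
\[
d=3,\ h\geq5;\qquad d=4,\ h\geq3;\qquad d\geq5,\ h\geq2.
\]
\end{mainthm}

For these covers the algorithm of \cite{LMN} therefore computes the whole cohomology class.

\subsubsection{The hyperelliptic class}
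Double covers can behave differently. Let $[\Hyp_g]$ be the pushforward to $\A_g$ of the fundamental class of the stack of hyperelliptic curves of compact type. Put $\Lambda(f,s)=\int_0^\infty f(it)t^{s-1}dt$ and
\[
\gamma_m=\prod_{i=1}^m\frac{|B_{2i}|}{4i},\qquad
c_{r,s}=\sum_{i=0}^r\sum_{j=0}^s\frac{ij}{(4i+4j+2)\,(2i+1)!\,(2j+1)!\,(2r-2i+2)!\,(2s-2j+2)!}.
\]

\begin{mainthm}[Section~\ref{sec:D}]\label{D}
For $g\geq18$ we have, in $H^\star(\A_g)$,
\[
[\Hyp_g]=\taut[\Hyp_g]+\frac{4\,\lambda_2\cdots\lambda_{g-3}}{\gamma_{g-2}}\sum_fC_f\,\Delta_f,
\qquad
C_f=\sum_{r+s=g-2}(-1)^sc_{r,s}\frac{\Lambda(f,2r+2)}{\Lambda(f,2g-2)}.
\]
For all sufficiently large $g$ every $C_f$ is nonzero, so $[\Hyp_g]$ is not tautological.
\end{mainthm}

\subsection{Proof strategy}
Hodge classes lift to square-integrable harmonic forms, which decompose according to the representations of Vogan and Zuckerman \cite{VZ}. This is also the starting point of \cite{BMM} for ball quotients. Non-tautological harmonic forms of type $(k,k)$ exist as soon as $k=g-1$, so our task is to show that many harmonic forms are exact. Dually, we must constrain the harmonic forms that come from compactly supported classes.

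Each representation has a Levi factor $\Sp_{2m}(\R)$, which carries its own top lambda class. The main step (Theorem~\ref{div}) shows that, for $m$ large, compact support forces divisibility by this class. This gains $m$ dimensions. For the trivial representation the statement goes back to Franke \cite{Fra}. Exactness of certain residual classes, and the use of pseudo-Eisenstein forms to detect them, appear in \cite{RS,Mun}. The link between low rank and constant terms is due to Howe and Li \cite{How,Li}; we prove directly the version we need.

\subsection{Prospects}
The Jacobian locus has dimension $3g-3$ and the classical Prym locus has dimension $3g$, so both lie just outside Theorem~\ref{B}. From dimension $3g-9$ onwards our argument no longer excludes representations with $m=g-4$, and we do not know whether their Hodge classes are algebraic. Our results are cohomological, and we do not know whether they hold in the Chow ring.

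\subsection{Outline of the paper}
\begin{itemize}
\item \textbf{Section~\ref{sec:harm}} recalls the decomposition of harmonic forms.
\item \textbf{Section~\ref{sec:growth}} shows that compact support forces a constant term to vanish.
\item \textbf{Section~\ref{sec:rank}} shows that this constant term is usually nonzero, and proves Theorem~\ref{A}.
\item \textbf{Section~\ref{sec:symbols}} constructs $\partial_f$ and proves Theorem~\ref{B}.
\item \textbf{Section~\ref{sec:app}} proves Theorems~\ref{C} and~\ref{D}.
\end{itemize}

\subsection*{Conventions and notation}
Cohomology has complex coefficients. We write $V=\R^{2g}$ for the standard symplectic space, $G=\Sp(V)$, $K=U(g)$, and $\g=\kk\oplus\p$ for the complexified Cartan decomposition. We identify $\Sym^2V_\C$ with $\g$ through
\[
X_{vw}(x)=\langle v,x\rangle w+\langle w,x\rangle v,
\qquad\text{so that}\qquad
[Y,X_{vw}]=X_{Yv,w}+X_{v,Yw}.
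\]
The Lagrangian Grassmannian is $\LG_g$. The restriction $H^\star(\LG_m)\to H^\star(\LG_{m-1})$ has kernel $(\lambda_m)$.

\section{Harmonic forms}\label{sec:harm}

\subsection{Decomposition}
Let $X=\Gamma\backslash G/K$. Pullback to a finite cover is injective on cohomology, so until Section~\ref{sec:symbols} we take $\Gamma$ to be a principal congruence subgroup of level at least $3$. A differential form on $X$ is a $K$-map $\omega\colon\W\p\to C^\infty(\Gamma\backslash G)$. Let $\Hc$ be the space of square-integrable harmonic forms and $\Pi$ the orthogonal projection onto it. We use two known facts.

First, the $L^2$-cohomology of $X$ is finite-dimensional, so $d+d^*$ has closed range, and
\[
\Hc=\bigoplus_\pi\Mult(\pi)\otimes\Hom_K(\W\p,\pi),\qquad \Mult(\pi)=\Hom_G(\pi,L^2(\Gamma\backslash G)).
\]
Here $\pi$ runs over the irreducible unitary representations with infinitesimal character $(g,\ldots,1)$ \cite{BC,BW}. The trivial representation contributes the ring $\Rc=H^\star(\LG_g)$ of polynomials in the Chern forms $\lambda_i$.

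Second, $\Hc^j\to H^j(X)$ is a morphism of mixed Hodge structures with image $W_jH^j(X)$ \cite[Theorem~5.4 and Remark~5.5]{HZ}.

Let $\Kc\subseteq\Hc$ be the kernel of this map, and put
\[
\J=\{\Pi\alpha:\alpha\text{ closed with compact support}\}.
\]
For harmonic $\eta$ we have $\int\alpha\wedge\eta=\int\Pi\alpha\wedge\eta$. By Poincar\'e duality, $\J$ and $\Kc$ are therefore each other's annihilators under the wedge pairing on $\Hc$. Both are bigraded.

\subsection{Width}
The weights of the diagonal torus of $K$ on $\p$ are $\pm(\epsilon_i+\epsilon_j)$ for $i\leq j$. A real cocharacter $H=(H_1,\ldots,H_g)$ defines a parabolic subalgebra $\q=\lf\oplus\uf$, where $\lf$ is the zero eigenspace of $H$ and $\uf$ is the sum of its positive eigenspaces. Suppose $H$ has $n_+$ positive and $n_-$ negative entries. We call $n=n_++n_-$ the \textbf{width}, and put $m=g-n$. The centraliser of $H$ is
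\[
L=\prod_iU(a_i,b_i)\times\Sp_{2m}(\R).
\]
Its compact dual $\check X_L$ is a product of Grassmannians with $\LG_m$. We write $\lambda_i'$ for the lambda classes of this last factor.

Let $R^\pm=\dim(\uf\cap\p^\pm)$ and $R=R^++R^-$, and let $e_\uf$ span $\W^R(\uf\cap\p)$. By \cite{VZ}, every $\pi$ contributing to $\Hc$ is a module $A_\q$; we fix one $H$ for each $\pi$. The only $K$-type common to $\pi$ and $\W\p$ is the type $\mu$ of highest weight $2\rho(\uf\cap\p)$. It occurs once in $\pi$ and determines $\pi$. If $v_\mu$ is its highest weight vector, the rule $\omega(e_\uf\wedge\beta)=\bar\omega(\beta)v_\mu$ gives an isomorphism
\begin{equation}\label{VZ}
\Hom_K(\W^{R+j}\p,\pi)\cong\big(\W^j(\lf\cap\p)^*\big)^{L\cap K}=H^j(\check X_L).
\end{equation}
These forms have Hodge type $(R^++j/2,R^-+j/2)$. The isomorphism is $\Rc$-linear, because invariant forms vanish on multivectors of nonzero $H$-weight.

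Let $\pi_1$ be the representation with $H=(0,\ldots,0,1,-1)$. It has $L=U(1,1)\times\Sp_{2g-4}(\R)$ and $R^+=R^-=g-1$.

\begin{lemma}\label{width}
We have $R\geq r(n):=ng-\frac34n^2+\frac12n$. If $g\geq10$, $n\leq3$ and $R^+=R^-$, then $\pi$ is trivial or equal to $\pi_1$.
\end{lemma}

\begin{proof}
The number $R$ counts the pairs $i\leq j$ with $H_i+H_j\neq0$, so $R\geq nm+\binom{n+1}2-n_+n_-\geq r(n)$. The difference $R^+-R^-$ is within $\binom{n+1}2$ of $m(n_+-n_-)$. Under the hypotheses $\binom{n+1}2<m$, so $n_+=n_-\leq1$. If $n=2$, then $R^+-R^-$ is the sign of the sum of the two nonzero entries.
\end{proof}

\subsection{The representation $\pi_1$}
For $\pi_1$ we have $m=g-2$, and the space \eqref{VZ} is
\[
B=H^\star(\mathbb P^1\times\LG_m)=H^\star(\LG_m)[x]/(x^2).
\]
We scale $x$ so that $\lambda_i$ acts as $\lambda_i'+x\lambda_{i-1}'$. In particular $\lambda_{g-1}$ acts as $x\lambda_m'$.

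\begin{lemma}\label{pairing}
There is a nondegenerate bilinear form $(\,,)$ on $\Mult(\pi_1)$ such that
\[
\int_X(\iota\otimes\eta)\wedge(\iota'\otimes\eta')=(\iota,\iota')\int_{\mathbb P^1\times\LG_m}\eta\eta'.
\]
\end{lemma}

\begin{proof}
Since $\pi_1$ is self-dual, the pairing is perfect on its isotypic part. Define $(\iota,\iota')$ by the case where $\eta=1$ and $\eta'$ is the class of a point. Let $B_0\subseteq B$ be the image of $\Rc$. Then $B=B_0+xB_0$. Moreover $B_0$ contains $x\lambda_m'B$, hence contains the two highest graded pieces of $B$.

Elements of $B_0$ may be moved across the pairing, which proves the formula when $\eta$ or $\eta'$ lies in $B_0$. If $\eta=xP$ with $P\in B_0$, moving $P$ reduces us to $\eta=x$. A class of complementary degree then lies in $B_0$.
\end{proof}

\section{Growth}\label{sec:growth}

\noindent We now restrict the elements of $\J$ to the boundary of torus rank one. Taking a constant term loses a little integrability, and Lemma~\ref{gap} restores it.

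\subsection{Weighted spaces}
For $x\in G$ let $w(x)\geq1$ be the largest inverse covolume of a sublattice of $x^{-1}\Z^{2g}$. This is a function on $X$ with Lipschitz logarithm. By Minkowski's second theorem it is comparable to the number of lattice points in a ball of any fixed radius.

On a Siegel set with torus coordinates $t_1\gg\cdots\gg t_g\gg1$ we have $w\asymp t_1\cdots t_g$. The Haar measure there has density $\delta_0^{-1}$, where $\delta_0^{1/2}=t_1^gt_2^{g-1}\cdots t_g$. Thus $w^q$ is integrable for $q<g+1$. Let $\Lc(c)$ be the space of functions or forms $F$ with $\int|F|^2w^c<\infty$.

\begin{lemma}\label{gap}
Let $F$ be an automorphic form on $\Gamma\backslash G$ whose generalised infinitesimal characters are regular and integral. If $F\in\Lc(-\varepsilon)$ for all $\varepsilon>0$, then $F\in\Lc(1-\varepsilon)$ for all $\varepsilon>0$.
\end{lemma}

\begin{proof}
We may assume that $F$ is not cuspidal. Consider a rational maximal parabolic with Levi factor $\GL_k\times\Sp_{2g-2k}$ and modulus $\delta$. As a function of the scalar $t\in\GL_k$, the constant term of $F$ is a finite sum of terms $\delta(t)^{1/2}t^s(\log t)^i$. The \emph{exponents} $s$ are integers. Let $c$ be the maximum of $s/k$ over all these parabolics and exponents.

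As $t\to\infty$ with the other Levi coordinates in a compact set, $w\asymp t^k$. So the hypothesis gives $c\leq0$. Conversely, if a real character $\nu$ of the torus bounds the exponents of an automorphic form along every maximal parabolic, then the form is $O(\delta_0^{1/2}\nu)$ on Siegel sets up to logarithmic factors \cite[Lemma~I.4.1]{MW}. Hence $|F|\ll\delta_0^{1/2}w^{c+\varepsilon}$, and it suffices to show that $2c$ is a nonzero integer.

Choose a term with $s=ck$. Fixing the remaining variables, we obtain a nonzero automorphic form $F'$ on $\SL_k(\R)$. After applying a central differential operator, we may assume it has an infinitesimal character $\chi=(\nu_1-c,\ldots,\nu_k-c)$. The $\nu_i$ are integers with distinct nonzero absolute values. By maximality of $c$, all exponents of $F'$ are nonpositive.

Let $\varrho$ be a smoothing of the distance function on the quotient of $\SL_k(\R)$, with bounded derivatives. By the estimate just quoted, $\|F'\|_\varepsilon^2=\int|F'|^2e^{-\varepsilon\varrho}$ is finite for all $\varepsilon>0$. An automorphic form equals its convolution with some test function. So each derivative of $F'$ has norm $O(\|F'\|_\varepsilon)$, uniformly for $\varepsilon\leq1$. For a central operator $z$ with formal adjoint $z^*$, integration by parts gives
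\[
\big(\chi(z)-\overline{\chi(z^*)}\big)\|F'\|^2_\varepsilon=O(\varepsilon)\|F'\|^2_\varepsilon .
\]
Thus $\chi$ is Hermitian, which means that $\{\nu_i\}$ is symmetric about $c$. Hence $2c=\max\nu_i+\min\nu_i$, a nonzero integer.
\end{proof}

In particular, $\Hc\subseteq\Lc(1-\varepsilon)$ for all $\varepsilon>0$.

\subsection{Constant terms}
Let $e$ be the first vector of the standard symplectic basis. Let $V'$ be the orthogonal complement of the plane spanned by $e$ and its dual basis vector. Put $M=\Sp(V')$, with maximal compact subgroup $K_M=U(g-1)$, and $X_M=\Gamma_M\backslash M/K_M$, where $\Gamma_M=\Gamma\cap M$.

The stabiliser of the ray through $e$ is $P=UAM$. Here $A=\{a_t:t>0\}$ with $a_te=te$, and $U$ has Lie algebra $\mathfrak n=\{X_{ev}:v\in e^\perp\}$. For $x=ua_tyk$ with $y\in M$, write $t(x)=t$. For a compact interval $I\subset\R_{>0}$ we have
\begin{equation}\label{count}
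\#\{\gamma\in\Gamma_P\backslash\Gamma:t(\gamma x)\in I\}\ll w(x),\qquad
w(ua_ty)\asymp w_M(y)\quad(t\in I).
\end{equation}
The first estimate counts lattice vectors $v$ of length $1/t$. The second follows by counting points of the lattice through its filtration by $\Z v$ and $v^\perp$.

Let $F$ be a $K$-finite vector in a subrepresentation of $L^2(\Gamma\backslash G)$ contributing to $\Hc$. Expand its constant term along $U$ as
\[
F_U(a_ty)=\sum_{s,i}t^s(\log t)^iF_{s,i}(y),\qquad\text{and put}\quad F^{(n)}=F_{n,0}\quad(0\leq n<g).
\]
Let $\mathsf V_n$ be the primitive part of $\W^nV'_\C$.

\begin{lemma}\label{const}
Each $F_{s,i}$ lies in $\Lc(1-\varepsilon)$ on $\Gamma_M\backslash M$, for all $\varepsilon>0$. The form $F^{(n)}$ has the infinitesimal character of $\mathsf V_n$.
\end{lemma}

\begin{proof}
Unfolding and using \eqref{count}, we find
\[
\int_I\int_{\Gamma_M\backslash M}|F_U(a_ty)|^2w_M^{-\varepsilon}\,dy\,dt\ll\int_{\Gamma\backslash G}|F|^2w^{1-\varepsilon}<\infty .
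\]
So $F_{s,i}\in\Lc(-\varepsilon)$. Its generalised infinitesimal character is obtained from $(g,\ldots,1)$ by deleting $|g-s|$, and Lemma~\ref{gap} applies. For $s=n$ this is the character of $\mathsf V_n$. The centre of the enveloping algebra acts semisimply on square-integrable automorphic forms.
\end{proof}

\subsection{Compactly supported classes}
Identify $\p=\g/\kk$ with $\p_M\oplus\mathfrak a_\C\oplus\mathfrak n_\C$. Regard $\mathsf V_n$ as a subspace of $\W^n\mathfrak n_\C$ through $v\mapsto X_{ev}$.

\begin{proposition}\label{vanish}
If $\omega\in\J^j$, then $\omega(\xi)^{(n)}=0$ for all $\xi\in\W^{j-n}\p_M\otimes\mathsf V_n$.
\end{proposition}

\begin{proof}
\emph{A decaying primitive.} Write $\omega=\Pi\alpha$ with $\alpha$ closed and compactly supported. We use the conjugation argument of Combes and Thomas \cite{CT}. The operator $Q=d+d^*+\Pi$ is invertible on $L^2$. Since $\log w$ is Lipschitz and $\Hc\subseteq\Lc(1/2)$, the difference $w^\varepsilon Qw^{-\varepsilon}-Q$ is bounded, and its norm tends to zero with $\varepsilon$. So $\beta=Q^{-1}\alpha$ lies in $\Lc(2\varepsilon)$ for small $\varepsilon>0$. By the Hodge decomposition, $\alpha-\omega=d\beta$.

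\emph{A test form.} The maps $\xi\mapsto\omega(\xi)_{s,i}$ define forms $\omega_{s,i}$ on $X_M$ with values in $\mathsf V_n^*$. By Lemma~\ref{const} and Kuga's formula \cite[II.3.1]{BW}, $\omega_{n,0}$ is closed and coclosed. Let $\phi$ be its conjugate-linear Hodge dual. This is a closed $\mathsf V_n$-valued form in $\Lc(1-\varepsilon)$.

The boundary map of Lie algebra homology on $\W^nV'\subseteq\W^n\mathfrak n$ is given by contraction with the symplectic form, so it kills $\mathsf V_n$. Contraction with a volume form of $U$ thus turns elements of $\mathsf V_n$ into closed left-invariant forms on $U$. In this way $\phi$ becomes a closed scalar form on $\Gamma_P\backslash G/K$. For a bump function $\chi(t)$, put
\[
\eta=\sum_{\gamma\in\Gamma_P\backslash\Gamma}\gamma^*\big(\chi(t)\,dt\wedge\phi\big).
\]
The sum is locally finite, and $\eta$ is closed. By Cauchy--Schwarz and \eqref{count},
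\[
\int_X|\eta|^2w^{-\varepsilon}\ll\int_{X_M}|\phi|^2w_M^{1-\varepsilon}<\infty,
\]
and the same holds for the sum of the absolute values of the terms. Hence $\beta\wedge\eta$ and $d\beta\wedge\eta$ are integrable. Stokes' theorem on complete manifolds \cite{Gaf} gives $\int(\alpha-\omega)\wedge\eta=0$.

\emph{Unfolding.} If $\chi$ is supported at large $t$, then $\eta$ is supported on lattices with a very short vector, so $\alpha\wedge\eta=0$. Therefore $\int\omega\wedge\eta=0$. Since $a_t$ acts on $\mathsf V_n$ by $t^n$, this unfolds to
\[
\sum_{s,i}\int\chi(t)\,t^{s-n}(\log t)^i\,dt\cdot\int_{X_M}\omega_{s,i}\wedge\phi=0 .
\]
Varying $\chi$, we see that each integral over $X_M$ vanishes. For $(s,i)=(n,0)$ this says $\|\omega_{n,0}\|^2=0$.
\end{proof}

\section{Rank}\label{sec:rank}

\noindent To use Proposition~\ref{vanish} we need to know when $F^{(n)}$ is nonzero. We detect this on Fourier coefficients of maximal rank.

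\subsection{Fourier coefficients}
For $r\leq g$ let $I_r\subseteq U(\g)$ be spanned by the minors $\det(X_{w_iw_j})_{1\leq i,j\leq r}$, where the $w_i$ span an isotropic subspace. The entries of such a minor commute. A smooth function on $\Gamma\backslash G$ has \textbf{rank less than $r$} if $I_r$ kills it. Since $I_r$ is stable under conjugation, it does not matter whether it acts on the left or the right.

For a rational Lagrangian $W\subseteq V$ there is a Fourier expansion $F=\sum F_T$, where
\[
F_T(\exp(X)x)=e^{T(X)}F_T(x)\qquad(X\in\Sym^2W).
\]
We view $T$ as a symmetric form on $W$. Rational isotropic frames are Zariski dense. So $F$ has rank less than $r$ if and only if, for every $W$, the coefficients with $\operatorname{rk}T\geq r$ vanish.

\begin{lemma}\label{rank}
Let $\pi$ have width $n$ with $2n<g$, and let $0\neq\iota\in\Mult(\pi)$. The maximal rank of a function in $\iota(\pi)$ is $2n$.
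\end{lemma}

\begin{proof}
Identify $\g^*$ with $\g$. The associated variety of $\pi$ is $K_\C\cdot(\uf\cap\p)$, up to complex conjugation \cite[Lemma~2.7]{Kob}. The variety $\mathcal V$ of its annihilator is the closure of the $G_\C$-saturation of this set \cite[Theorem~8.4]{Vog}. The symbol of a minor takes the value $\det\langle Yw_i,w_j\rangle$ at $Y\in\g$, up to a constant.

Decompose $V_\C=V_+\oplus V_0\oplus V_-$ by the sign of $H$, so that $\dim V_\pm=n$. Elements of $\uf$ map $V_+\oplus V_0$ into $V_+$, hence have rank at most $2n$. So the symbol of a minor $D$ of size $2n+1$ vanishes on $\mathcal V$. It follows that some element of the annihilator has the same symbol as a power $D^k$.

Choose a Lagrangian $W$ containing the frame of $D$, and take the component of this element of weight $2k(2n+1)$ for the centre of $\GL(W)$. In filtration degree $k(2n+1)$, this weight occurs only in $\Sym^{k(2n+1)}(\Sym^2W)$. So the component equals $D^k$, and $D^k$ kills $\pi$. Hence all Fourier coefficients of rank greater than $2n$ vanish.

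For the lower bound, match the indices $i$ with $H_i\neq0$ to distinct indices $i'$ with $H_{i'}=0$. Let $Y\in\uf\cap\p$ be a sum of root vectors for the roots $\operatorname{sgn}(H_i)(\epsilon_i+\epsilon_{i'})$. Then $Y$ is a nondegenerate element of the symmetric square of a $2n$-dimensional isotropic subspace. The symbol of some minor of size $2n$ is nonzero at $Y$, so $I_{2n}$ does not kill $\pi$.
\end{proof}

\begin{lemma}\label{equiv}
Let $F$ have rank at most $r<g$. Let $T$ have rank $r$, with $e$ in its radical. Then $F_T(ua_tx)=t^{r/2}F_T(x)$ for all $u\in U$.
\end{lemma}

\begin{proof}
The functions of rank at most $r$ are stable under right translation and differentiation. On them consider the functional $\ell(F)=F_T(1)$. It suffices to show that $\ell X_{ve}=\frac r2\langle v,e\rangle\ell$ for every $v\in V$.

For $X\in\Sym^2W$ put $\tilde X=X-T(X)$, so that $\ell\tilde X=0$. For $Y\in\g$ we have
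\[
\ell Y\tilde X_1=\ell[Y,X_1],\qquad
\ell Y\tilde X_1\tilde X_2=T\big([[Y,X_1],X_2]\big)\ell,\qquad
\ell Y\tilde X_1\tilde X_2\tilde X_3=0 .
\]
Choose $w_1,\ldots,w_r\in W_\C$ with $T(X_{w_iw_j})=\delta_{ij}$. The minor of the frame $(e,w_1,\ldots,w_r)$ is
\[
D=\tilde X_{ee}+\sum_i\big(\tilde X_{ee}\tilde X_{w_iw_i}-\tilde X_{ew_i}^2\big)+(\text{terms of degree at least }3).
\]
Choose $Y$ with $Ye=v$. Using that $e$ is in the radical, we compute
\[
[Y,X_{ee}]=2X_{ve},\qquad T\big([[Y,X_{ee}],X_{w_iw_i}]\big)=0,\qquad T\big([[Y,X_{ew_i}],X_{ew_i}]\big)=\langle v,e\rangle .
\]
The identity $\ell YD=0$ therefore reads $2\ell X_{ve}=r\langle v,e\rangle\ell$.
\end{proof}

\subsection{Divisibility}
Fix $n\geq1$ with $2n+2\leq g$. For each $\pi$ of width $n$, permute the coordinates so that $H_1=0$. Then $H$ is a cocharacter of $K_M$ and commutes with $A$. The restriction of $\mu$ to $K_M$ is multiplicity free. Let $\mu_M$ be the summand generated by $v_\mu$.

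The highest weight of $\mu$ has the entry $n_+-n_-$ in each of the $m$ places where $H$ vanishes. That of $\mu_M$ is obtained by deleting one of these. As $m-1>n$, the deleted entry is still the most frequent one, so $\mu_M$ determines $\mu$.

Consider the square-integrable automorphic forms on $\Gamma_M\backslash M$ with the infinitesimal character of $\mathsf V_n$. Let $\mathcal S$ be their quotient by the forms of rank less than $2n$. It is a direct sum of irreducible unitary modules.

\begin{lemma}\label{types}
Let $\pi$ have width $n$. The only $K_M$-type of $\mu$ which can occur in $\mathcal S$ is $\mu_M$.
\end{lemma}

\begin{proof}
By \cite{SR}, an irreducible summand of $\mathcal S$ is a module $A_{\q'}(\lambda)$. Here $\lambda$ is an extreme weight of $\mathsf V_n$ which is zero on the roots of $\lf'$ and nonnegative on those of $\uf'$. Thus $\lambda$ has $n$ entries $\pm1$ and the rest zero. By \cite[Theorem~5.3]{VZ}, the highest weight $\nu$ of any $K_M$-type is $\lambda+2\rho(\uf'\cap\p_M)$ plus a sum of roots of $\uf'\cap\p_M$. Therefore
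\[
\langle\nu,\lambda\rangle\geq n+\sum_{\alpha\in\Delta(\p_M)}\max(\langle\alpha,\lambda\rangle,0)
=\sum_{\alpha\in\Delta(\p)}\max(\langle\alpha,\lambda\rangle,0).
\]
The right side is the largest eigenvalue of $\lambda$ on $\W\p$.

Suppose $\nu$ occurs in $\mu$. Let $\lambda^+$ be the permutation of $\lambda$ which is dominant for the ordering used to define $v_\mu$. Then $\langle2\rho(\uf\cap\p),\lambda^+\rangle$ equals this largest eigenvalue. So every root of $\p$ positive on $\lambda^+$ is a root of $\uf$. Apply this to the roots $\pm2\epsilon_i$. Since $\lambda^+$ and $H$ both have $n$ nonzero entries, we get $\lambda^+=\operatorname{sgn}H$.

Thus $\lambda$ is $K_M$-conjugate to $\operatorname{sgn}H$, and the type $\nu$ meets the top eigenspace of $\operatorname{sgn}H$ in $\mu$. That eigenspace is generated by $v_\mu$ under $U(n_+)\times U(m)\times U(n_-)$. The middle factor acts on it by a character and the other two lie in $K_M$. So it is contained in $\mu_M$.
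\end{proof}

\begin{theorem}\label{div}
Let $\omega\in\J^j$. Let $n$ be the largest width of a representation in which $\omega$ has a nonzero component, and suppose $n\geq1$ and $2n+2\leq g$. Then for every $\pi$ of width $n$,
\[
\omega_\pi\in\Mult(\pi)\otimes\lambda_m'H^\star(\check X_L),\qquad m=g-n.
\]
In particular $j\geq r(n)+2(g-n)$.
\end{theorem}

\begin{proof}
Suppose not. Then $\bar\omega_\pi$ survives restriction from $\LG_m$ to $\LG_{m-1}$. So there is an $(L\cap K_M)$-invariant $\beta\in\W(\lf\cap\p_M)$ for which $\iota=\bar\omega_\pi(\beta)\in\Mult(\pi)$ is nonzero. Put $\xi=e_\uf\wedge\beta$, so that $\omega_\pi(\xi)=\iota(v_\mu)$.

The identification $\p=\p_M\oplus\mathfrak a_\C\oplus\mathfrak n_\C$ commutes with $H$. It takes $\uf\cap\p$ to
\[
(\uf\cap\p_M)\oplus\{X_{ev}:v\in V_+\}.
\]
Since $V_+$ is isotropic of dimension $n$, we have $\xi\in\W\p_M\otimes\mathsf V_n$. We show that, after translating $\omega$, the image of $\omega(\xi)^{(n)}$ in $\mathcal S$ is nonzero. This contradicts Proposition~\ref{vanish}.

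\emph{The component $\pi$.} By Lemma~\ref{rank}, some Fourier coefficient $T$ of rank $2n$ is nonzero on $\iota(\pi)$. Translating $\omega$ by $\Sp_{2g}(\Z)$, which preserves $\J$, we may assume that $e$ is in the radical of $T$. By Lemma~\ref{equiv}, the restriction $F_T|_M$ is a Fourier coefficient of $F^{(n)}$ of rank $2n$, for every $F\in\iota(\pi)$.

If $F_T|_M$ vanished for all $F\in\iota(\mu)$, then $F_T$ would vanish on $UAMK=G$ for these $F$, and hence for all $F\in\iota(\pi)$. So the map $\mu\to\mathcal S$ is nonzero. By Lemma~\ref{types}, it is nonzero on $v_\mu$.

\emph{The other components.} A component of width less than $n$ is killed by $I_{2n}$. So is its constant term, which therefore vanishes in $\mathcal S$. Now let $\pi'\neq\pi$ have width $n$. The vector $\xi$ is killed by $\uf\cap\kk_M$, and $L\cap K_M$ acts on it as on $v_\mu$. So it generates a $K_M$-type isomorphic to $\mu_M$. As $\mu_M\not\cong\mu_M'$, Lemma~\ref{types} applied to $\pi'$ shows that $\omega_{\pi'}(\xi)^{(n)}$ vanishes in $\mathcal S$.
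\end{proof}

\subsection{Proof of Theorem~\ref{A}}\label{sec:A}

\begin{corollary}\label{cor}
If $g\geq12$ and $k\leq2g-4$, then $\J^{k,k}\subseteq\Rc$. If $g\geq18$ and $k\leq3g-10$, then
\[
\J^{k,k}\subseteq\Rc\oplus\big(\Mult(\pi_1)\otimes\lambda_{g-2}'B\big).
\]
\end{corollary}

\begin{proof}
Let $\omega\in\J^{k,k}$ have largest width $n$, so that $r(n)\leq2k$. The function $r$ is concave, with
\[
r(5)=5g-\tfrac{65}4,\qquad r(7)=7g-\tfrac{133}4,\qquad r(g)=\tfrac14g^2+\tfrac12g .
\]
Hence $n\leq4$ in the first case and $n\leq6$ in the second. In both cases $2n+2\leq g$ and $2k\leq6g-20$.

For $n=4,5,6$ the bound $r(n)+2(g-n)$ equals $6g-18$, $7g-\frac{105}4$ and $8g-36$ respectively. So Theorem~\ref{div} gives $n\leq3$. By Lemma~\ref{width}, only $\pi_1$ and the trivial representation occur in $\omega$. By Theorem~\ref{div} again, the $\pi_1$-component is divisible by $\lambda_{g-2}'$. It therefore vanishes unless $k\geq(g-1)+(g-2)$.
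\end{proof}

A Hodge class of dimension $k\leq2g-4$ lifts to a harmonic form of type $(N_g-k,N_g-k)$. Its components in nontrivial representations pair to zero with $\Rc$, hence with $\J$. They therefore lie in $\Kc$, and the class is represented by an element of $\Rc$. This proves Theorem~\ref{A}. \qed

\section{Modular symbols}\label{sec:symbols}

\noindent From now on $\Gamma=\Sp_{2g}(\Z)$, $g\geq18$ and $m=g-2$. Corollary~\ref{cor} descends to $\A_g$ from a level cover. It remains to understand the contribution of $\pi_1$, and for this we use the boundary of torus rank two.

\subsection{The maps $\partial_f$}
Write a period matrix in blocks of sizes $m$ and $2$, and define a positive binary form $Y$ by
\[
\tau=\begin{pmatrix}\tau_1&z\\z^t&\tau_2\end{pmatrix},\qquad Y=\im\tau_2-\im z^t(\im\tau_1)^{-1}\im z .
\]
Let $\sigma$ be the point of the upper half-plane for which $(\sigma,1)$ is $Y$-isotropic. Let $P_2$ be the corresponding parabolic, with Levi factor $\GL_2\times\Sp_{2m}$. Let $\Gamma^+$ be the group of integral points of $P_2(\R)^\circ$, and $X^+=\Gamma^+\backslash G/K$. The map
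\[
(\det Y,\sigma,\tau_1)\colon X^+\to\R_{>0}\times\A_1\times\A_m
\]
is a bundle of compact nilmanifolds of dimension $4m+3$.

For $a\in\Z^2$, the vector $za$ is a point of the universal abelian variety over $\A_m$. Let $\theta(a)$ be the pullback of the Betti form, which represents the symmetric theta class trivialised along the zero section. It is quadratic in $a$, and extends to a bilinear expression $\theta(a,b)$ in $a,b\in\C^2$. The Betti form has rank $2m$, so $\theta(a)^{m+1}=0$. Polarising gives $\theta(a,b)\theta(a)^m=0$.

The $1$-form $\vartheta=d^cY$ takes values in symmetric bilinear forms, and $d\vartheta(a,b)$ is a constant multiple of $\theta(a,b)$. Hence, with $b_1,b_2$ the standard basis of $\Z^2$, the form
\[
\kappa(a)=\vartheta(a,b_1)\wedge\vartheta(a,b_2)\wedge\theta(a)^m/m!
\]
is closed. It has degree $2g-2$, both as a form and as a polynomial in $a$. It is equivariant under $\SL_2(\R)$, and invariant under $\Sp_{2m}(\R)$ and the unipotent radical.

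For $\gamma\in H^j(\A_g)$, pull back to $X^+$ and integrate $\gamma\wedge\kappa$ along the fibres. This gives an element of
\[
H^1(\A_1,\Sym^{2g-2})\otimes H^{j-2g+2}(\A_m).
\]
A cusp form $f\in S_{2g}$ defines the Eichler--Shimura form $\Phi\mapsto f(\sigma)\Phi(\sigma,1)d\sigma$, with values in the dual local system. It differs from a compactly supported closed form $\psi_f$ by the differential of a rapidly decreasing section. Pairing with $\psi_f$ defines
\[
\partial_f\gamma\in H^{j-2g+2}(\A_m).
\]

On $X^+$ the Hodge bundle is a $P_2(\R)^\circ$-equivariant extension of a flat bundle of rank two by the Hodge bundle of $\A_m$. So $\partial_f(\lambda_i\gamma)=\lambda_i\partial_f\gamma$. Since $\partial_f1=0$ for degree reasons, $\partial_f$ kills all tautological classes.

\subsection{The boundary formula}
Consider the part of the second Voronoi compactification of torus rank at most two. Near torus rank two it is the torus embedding of the Farey fan, whose two-dimensional cones are all equivalent to the cone of diagonal forms. Let $\nu\colon D\to\overline\A_g$ be the normalisation of the locus of torus rank two. Then $D$ is the quotient, by the signed permutations of $\Z^2$, of a $\mathbb P^1$-bundle over the fibre square of the universal abelian variety. Let $p\colon D\to\A_m$ be the projection.

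Let $\zeta(a)$ be the average of $\theta(a)^m/m!$ over the signed permutations. For an algebraic cycle $Z$ on $\A_g$ with an extension $\overline Z$, define
\[
\Phi_Z(a_1,a_2)=a_1a_2\;p_\star\big(\nu^\star[\overline Z]\cdot\zeta(a)\big)\in H^\star(\A_m)[a_1,a_2].
\]

\begin{proposition}\label{boundary}
There is a constant $c_g\neq0$, depending only on $g$, such that
\[
\partial_f[Z]=c_g\int_0^{i\infty}f(\sigma)\,\Phi_Z(\sigma,1)\,d\sigma .
\]
\end{proposition}

\begin{proof}
Let $u$ be a closed compactly supported form on $\A_m$. Let $\chi\colon\R_{>0}\to\R$ be $0$ near zero and $1$ near infinity. For any $S>0$, the number $\int\partial_f[Z]\wedge u$ is, up to sign, the pairing of $[Z]$ with the compactly supported closed form
\[
\Omega_S=d\chi(S^{-2}\det Y)\wedge\psi_f(\kappa)\wedge u
\]
on $X^+$. We compute the limit of $\Omega_S$ as a current on the torus embedding as $S\to\infty$. The supports stay in a fixed compact set, so this limit may be paired with $[\overline Z]$.

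Work over the region where $Y$ lies in one cone of the fan, with generators $n_1,n_2,n_3$ and toric coordinates $q_1,q_2,q_3$. Up to constant factors and smooth terms, we have $Y=\sum y_in_i$ with $y_i=-\log|q_i|$, and $\vartheta=\sum n_i\,d\arg q_i$. Also
\[
d\chi\wedge\psi_f=S^{-2}\sum_{i<j}h_{ij}(Y/S)\,dy_i\wedge dy_j,
\]
where the $h_{ij}$ are bounded and have bounded support.

Each term of $\Omega_S$ thus has at most two factors $dy_i$ and two factors $d\arg q_i$. Against a smooth test form, a complete pair $dy_i\wedge d\arg q_i$ contributes $O(S)$, while an unpaired factor is integrable. So only the terms with two complete pairs survive in the limit.

By dominated convergence, the term with pairs $i,j$ tends to a current of integration over the stratum $q_i=q_j=0$. Its coefficient is the integral of $d\chi\wedge\psi_f$ over the cone spanned by $n_i,n_j$, applied to the coefficient of $d\arg q_i\wedge d\arg q_j$ in $\kappa$. For the diagonal cone, $\sigma$ runs along the imaginary axis and that coefficient is $a_1a_2\theta(a)^m/m!$. Finally, $\psi_f$ and the Eichler--Shimura form have the same integral from $0$ to $i\infty$.
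\end{proof}

Put $\ell_r=\int_0^{i\infty}f(\sigma)\sigma^{2r+1}d\sigma=(-1)^{r+1}\Lambda(f,2r+2)$. The functional equation gives $\ell_r=\ell_{m-r}$.

\begin{lemma}\label{product}
We have $\partial_f\Delta=c_g\ell_m/4$, and this is nonzero for every eigenform $f$.
\end{lemma}

\begin{proof}
The locus of torus rank two in $\overline\A_1\times\overline\A_{g-1}$ has two components. On one, the second factor has torus rank two. This component is ruled by the fibres of the $\mathbb P^1$-bundle, so it contributes nothing to $\Phi$.

On the other, both factors have torus rank one. It is the locus where one column of $z$ vanishes, and each factor contributes $\frac12$ from its sign automorphism. Hence
\[
\Phi(a_1,a_2)=\tfrac14\,a_1a_2\cdot\tfrac12\big(a_1^{2m}+a_2^{2m}\big),
\]
which gives the formula. The point $2g-2$ lies in the region where the Euler product of $f$ converges absolutely, so $\ell_m\neq0$.
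\end{proof}

\subsection{Exact forms}

\begin{lemma}\label{exact}
For each $f\in S_{2g}$ there is $\xi_f\in\Kc^{g,g}$ such that
\[
\int_X\omega\wedge P\wedge\xi_f=\partial_f[\omega]\int_{\LG_m}P
\]
for all $\omega\in\Hc^{g-1,g-1}$ and all $P\in\Rc$ of degree $2N_m$.
\end{lemma}

\begin{proof}
Put $\phi_f=f(\sigma)d\sigma\wedge\kappa(\sigma,1)$ and
\[
\Theta_f=d\sum_{\gamma\in\Gamma^+\backslash\Gamma}\gamma^*\big(\chi(\det Y)\phi_f\big).
\]
The sum is locally finite. The nonzero terms of $\Theta_f$ correspond to isotropic sublattices of rank two with covolume in a fixed compact interval. A term of shape $\sigma$ has norm $O(|f(\sigma)|(\im\sigma)^g)$, which decreases rapidly in the lengths of a reduced basis. So the sum of the absolute values is $O(w^2)$, which is square-integrable. Since $\Theta_f$ is exact, $\Pi\Theta_f\in\Kc$. Unfolding gives
\begin{equation}\label{unfold}
\int_X\omega\wedge P\wedge\Pi\Theta_f=\int_{X^+}\omega\wedge P\wedge d\chi\wedge\phi_f .
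\end{equation}

On $X^+$, compare the Chern connection with the direct sum of the flat connection and the connection pulled back from $\A_m$. Both are $P_2(\R)^\circ$-invariant, so the transgression forms are bounded. By Stokes' theorem we may replace $P$ in \eqref{unfold} by its counterpart on $\A_m$. This is $\int_{\LG_m}P$ times a fixed invariant volume form.

What remains is the pairing defining $\partial_f[\omega]$, because $\omega$ has moderate growth. A constant multiple of the $(g,g)$-part of $\Pi\Theta_f$ is the required form.
\end{proof}

We need one input from the classification of automorphic representations:
\begin{equation}\label{mult}
\dim IH^{2g-2}(\A_g^{\mathrm{Sat}})\leq\dim H^{2g-2}(\LG_g)+\dim S_{2g}.
\end{equation}
See the proofs of \cite[Theorem~33]{HT} and \cite[Theorem~2.4]{CPT}, and the discussion in \cite[\S1.2]{GGI}. The bound rests on Arthur's classification, whose last outstanding ingredient is supplied by \cite{HD}. Theorems~\ref{A} and~\ref{C} do not use it. As intersection cohomology agrees with $\Hc$, it gives $\dim\Mult(\pi_1)\leq\dim S_{2g}$.

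By Lemma~\ref{width}, only $\pi_1$ and the trivial representation contribute to $\Hc^{g-1,g-1}$ and $\Hc^{g,g}$. In particular $\Delta=[\iota_0\otimes1]$ modulo tautological classes, for some $\iota_0\in\Mult(\pi_1)$. Write $\partial_f\iota=\partial_f[\iota\otimes1]$.

\begin{lemma}\label{hecke}
The space $\Mult(\pi_1)$ has a basis of Hecke eigenvectors $\iota_f$, indexed by the eigenforms and with distinct eigenvalues, such that $\iota_0=\sum_f\iota_f$ and $\partial_{f'}\iota_f=0$ for $f'\neq f$. The classes $\Delta_f=[\iota_f\otimes1]$ satisfy $\taut\Delta_f=0$ and $\Delta=\sum_f\Delta_f$.
\end{lemma}

\begin{proof}
The Hecke algebra acts by commuting normal operators, so there is a basis of eigenvectors. Let $\iota$ be one with $\partial_f\iota\neq0$. By the proof of Lemma~\ref{exact}, the constant term of $\iota(\pi_1)$ along $P_2$ pairs nontrivially with $f$ on $\SL_2$ and with the constant function on $\Sp_{2m}$.

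The infinitesimal character forces the accompanying twist of $\GL_2$ to be $|\det|^{\pm1/2}$. Let $\alpha_p^{\pm1}$ be the unitary Satake parameters of $f$. Then those of $\iota$ are
\[
\alpha_p^{\pm1}p^{\pm1/2}\qquad\text{and}\qquad p^j\quad(|j|\leq m).
\]
Their sum determines $\alpha_p+\alpha_p^{-1}$. So each eigenvector is detected by at most one $f$.

By Lemma~\ref{product}, each $f$ detects some eigencomponent of $\iota_0$. Together with \eqref{mult}, this gives the basis. Finally, $\taut$ commutes with Hecke correspondences, and these act on tautological classes by their degrees. The eigenvalues of $\iota_f$ differ from the degrees, so $\taut\Delta_f=0$.
\end{proof}

Each $\Delta_f$ is thus a combination of Hecke translates of $\Delta$. It lies in the span of the tautological classes and the loci of abelian varieties containing an elliptic curve, as predicted by \cite[Conjecture~2]{GGI}.

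\begin{lemma}\label{xdies}
The image of $\Mult(\pi_1)\otimes xB$ in $H^\star(\A_g)$ is tautological.
\end{lemma}

\begin{proof}
Write the $\pi_1$-component of $\xi_f$ as $\iota'\otimes x+\iota''\otimes\lambda_1'$. Apply Lemmas~\ref{exact} and~\ref{pairing} to $\omega=\iota\otimes1$.

First take $P=\lambda_2\cdots\lambda_{m-1}\lambda_{g-1}$. It acts as $x\lambda_2'\cdots\lambda_m'$ and vanishes on $\LG_m$. So $(\iota,\iota'')=0$ for all $\iota$, and $\iota''=0$. Next take $P=\lambda_1\cdots\lambda_m$. This shows that $\iota\mapsto(\iota,\iota')$ is a nonzero multiple of $\partial_f$.

By Lemma~\ref{hecke}, the vectors $\iota'$ span $\Mult(\pi_1)$ as $f$ varies. Since $[\xi_f]=0$, the classes $[\iota'\otimes x]$ are tautological. Finally $xB=\Rc\cdot x$.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}\label{sec:B}
Lift $\gamma$ to a harmonic form of the same Hodge type. By Corollary~\ref{cor}, its components outside $\pi_1$ and the trivial representation annihilate $\J$, so they vanish in cohomology. Since $(\lambda_m')^2=0$, Lemma~\ref{pairing} shows the same for the elements of $\Mult(\pi_1)\otimes\lambda_m'B$ of this degree. By Lemma~\ref{xdies}, multiples of $x$ give tautological classes.

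The quotient $B/(x,\lambda_m')$ has as basis the squarefree monomials in $\lambda_1,\ldots,\lambda_{g-3}$. Hence
\[
\gamma=\gamma_0+\sum_fP_f\,\Delta_f,
\]
where $\gamma_0$ is tautological and each $P_f$ is a combination of such monomials. Applying $\taut$ gives $\gamma_0=\taut(\gamma)$. Applying $\partial_f$ gives $\partial_f\gamma=P_f\,\partial_f\Delta$. This proves the formula, and shows that the expression is unique.

All the classes $P_f\Delta_f$ are complex combinations of the algebraic classes named in (1), which gives (1) and (2). For (3), the top degree of $R^\star(\A_{g-2})$ is $\binom{g-2}2$, and
\[
N_g-(g-1)-\binom{g-2}2=2g-2 .
\]
The cycle $\lambda_1\cdots\lambda_{g-3}[\A_1\times\A_{g-1}]$ has this dimension, and $\partial_f$ does not kill it. \qed

\section{Applications}\label{sec:app}

\subsection{Prym classes}\label{sec:C}
The Prym class is an algebraic cycle of dimension $k=3h-3+b$. We have
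\[
2\tilde g-k=(2d-5)(h-1)+r-b .
\]
So the hypotheses of Theorem~\ref{C} say that $\tilde g\geq12$ and $k\leq2\tilde g-4$, and Theorem~\ref{A} applies. \qed

\subsection{The hyperelliptic class}\label{sec:D}

\subsubsection{Two integrals in genus zero}
On a space of stable rational curves, regard the first $2h+2$ markings as the branch points of an admissible double cover. Call a node \emph{even} or \emph{odd} according to the number of branch points on either side. The Jacobian of the cover is compact unless some even node has branch points on both sides, and $\lambda_h$ vanishes on those divisors.

Each further marking gives a section of the Jacobian, defined up to sign, namely the difference of its two preimages. With one further marking, giving a section $z$, put
\[
A_h=\int_{\Mbar_{0,2h+3}}\lambda_h\,\frac{\theta(z)^h}{h!}.
\]
With two further markings $p_1,p_2$, giving sections $z_1,z_2$, consider the curve class
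\[
Z_h=\lambda_h\,\frac{\theta(a_1z_1+a_2z_2)^h+\theta(a_1z_1-a_2z_2)^h}{2\,h!}\qquad\text{on }\Mbar_{0,2h+4}.
\]

\begin{lemma}\label{genus0}
We have $A_h=1$ for all $h\geq0$, and
\[
\int\lambda_1Z_h=\sum_{i+j=h}\binom{2h+2}{2i+1}\frac{ij}{4h+2}\,a_1^{2i}a_2^{2j}.
\]
\end{lemma}

\begin{proof}
On an abelian scheme of relative dimension $i$ we have $\theta^{i+1}=0$. So $Z_h$ has degree zero on an odd divisor with $p_1,p_2$ on the same side. On an odd divisor separating $p_1$ from $p_2$, with covers of genera $i$ and $j$, it has degree $A_iA_ja_1^{2i}a_2^{2j}$. On the divisor $p_1=p_2$ it has degree
\[
\tfrac12A_h\big((a_1+a_2)^{2h}+(a_1-a_2)^{2h}\big).
\]
On the other even divisors it has degree zero.

Choose two branch points $w_1,w_2$ and pull back the relation $(p_1p_2|w_1w_2)=(p_1w_1|p_2w_2)$ from $\Mbar_{0,4}$. This gives
\[
A_h\sum_{i+j=h}\binom{2h}{2i}a_1^{2i}a_2^{2j}=\sum_{i+j=h}\binom{2h}{2i}A_iA_j\,a_1^{2i}a_2^{2j},
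\]
so $A_h=A_1^h$. For $h=1$, the class $\lambda_1$ has degree $\frac12$ on $\Mbar_{0,4}$. The class $\theta(z)$ has degree $4$ on the elliptic curve, hence degree $2$ on its quotient. So $A_1=1$.

By \cite{CH}, the class $\lambda_1$ on $\Mbar_{0,2h+2}$ is a sum of boundary divisors, in which an odd divisor of genera $(i,j)$ has coefficient $ij/(4h+2)$. The second formula follows.
\end{proof}

\subsubsection{The formula}
Extend $[\Hyp_g]$ by the pushforward of $[\Mbar_{0,2g+2}]/(2\,(2g+2)!)$. The locus of torus rank two pulls back to the strata with two even nodes. Each even node has two preimages, so the corresponding toric coordinate pulls back to the square of the smoothing parameter. Each stratum therefore has multiplicity $4$.

Such a stratum is a chain of three components, whose covers have genera $g_1,g_0,g_2$ with sum $m$. Order the two nodes, at the cost of a factor $\frac12$. There are then $(2g+2)!/\prod(2g_i+2)!$ strata with given genera, each isomorphic to
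\[
\Mbar_{0,2g_1+3}\times\Mbar_{0,2g_0+4}\times\Mbar_{0,2g_2+3}.
\]
Up to signs, the two columns of the extension class are $(z,z_1,0)$ and $(0,z_2,z)$.

Integrate against $\lambda_1\lambda_m$. For dimension reasons, $\lambda_1$ must be placed on the middle factor. Lemma~\ref{genus0} gives
\[
\int\lambda_1\lambda_m\,\Phi_{\Hyp_g}
=a_1a_2\sum_{g_1+g_0+g_2=m}\frac{a_1^{2g_1}a_2^{2g_2}\int\lambda_1Z_{g_0}}{\prod_i(2g_i+2)!}
=\sum_{r+s=m}c_{r,s}\,a_1^{2r+1}a_2^{2s+1}.
\]

The hyperelliptic locus has dimension $2g-1\leq3g-10$. By Theorem~\ref{B}, the class $\partial_f[\Hyp_g]$ is tautological, so by its degree it is a multiple of $\lambda_2\cdots\lambda_{m-1}$. Since $\int\lambda_1\cdots\lambda_m=\gamma_m$ \cite{vdG}, Proposition~\ref{boundary} gives
\[
\partial_f[\Hyp_g]=\frac{c_g}{\gamma_m}\sum_{r+s=m}c_{r,s}\,\ell_r\cdot\lambda_2\cdots\lambda_{m-1}.
\]
Dividing by $\partial_f\Delta=c_g\ell_m/4$ proves the formula of Theorem~\ref{D}.

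\subsubsection{Nonvanishing}
The terms $(r,s)$ and $(s,r)$ of $C_f$ are equal, so consider those with $r\geq s$. Put
\[
d_s=\sum_{j=0}^s\frac{j}{(2j+1)!\,(2s-2j+2)!},\qquad
\sum_sd_sy^{2s}=\frac{\cosh y-1}{2y^2}\Big(\cosh y-\frac{\sinh y}y\Big).
\]
We have
\[
\sum_{i=0}^r\frac1{(2i+1)!\,(2r-2i+2)!}=\frac{2^{2r+2}-1}{(2r+3)!},
\]
and this sum is concentrated near $i=r/2$. Also $i/(4i+4j+2)$ increases to $\frac14$ as $i\to\infty$. Hence
\[
(2r+1)!\,c_{r,s}\leq\frac{4^rd_s}{4r^2},
\]
with asymptotic equality for fixed $s$ as $r\to\infty$. Moreover
\[
\frac{\Lambda(f,2r+2)}{\Lambda(f,2m+2)}=(2\pi)^{2s}\,\frac{(2r+1)!}{(2m+1)!}\cdot\frac{L(f,2r+2)}{L(f,2m+2)}.
\]
By Deligne's bound, the last ratio tends to $1$ uniformly in $f$ and $s\leq m/4$. For $m/4<s\leq m/2$ it is bounded by a fixed power of $s$, by the convexity bound. Since $d_s\leq s\,4^{s+1}/(2s+3)!$, dominated convergence applies, uniformly in $f$:
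\[
\frac{2m^2(2m+1)!}{4^m}\,C_f\longrightarrow\sum_s(-\pi^2)^sd_s=-\frac1{\pi^2}\qquad(g\to\infty).
\]
So for large $g$ every $C_f$ is nonzero. Then $\partial_f[\Hyp_g]\neq0$, and the class is not tautological. This completes the proof of Theorem~\ref{D}. \qed

\begin{remark}
The constants can be tested at $g=6$, although this is outside the range proved above. For the discriminant form, $\Lambda(f,10):\Lambda(f,8):\Lambda(f,6)=48:25:20$. With $c_{3,1}=1/134400$ and $c_{2,2}=41/2419200$, we get $C_f=-1/1451520$. The correction term in Theorem~\ref{D} is then
\[
-3840\,\lambda_2\lambda_3\Big([\A_1\times\A_5]-\frac{2730}{691}\lambda_5\Big).
\]
The table of hyperelliptic classes in \cite{LMN}, divided by $14!$, gives $-241332480/691$ as the coefficient of $\lambda_2\lambda_3\lambda_5$ in $\taut[\Hyp_6]$. Adding the correction cancels the denominator $691$ and leaves the integer $-334080$, as one expects of an actual cycle.
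\end{remark}

\end{document}
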